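\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{fact}[tm]{Fact}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{ex}[tm]{Example}
\newtheorem{setup}[tm]{Set-up}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\IC}{\mathscr{IC}}
\newcommand{\St}{\mathscr S}
\newcommand{\w}{\widetilde}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\gr}{\mathrm{gr}}

\title{Symplectic compactification of Ng\^o strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
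We prove that the normalization of every support of a Lagrangian fibration is again the base of a Lagrangian fibration of a symplectic variety, and that this fibration accounts for the corresponding Ng\^o string up to a local system with restricted ramification. The result is local on the base, allows arbitrary symplectic singularities, and holds for all projective morphisms with isotropic fibers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Two kinds of morphisms govern the topology of holomorphic symplectic varieties: symplectic resolutions and Lagrangian fibrations. For the first kind, the Decomposition Theorem has a geometric explanation. Kaledin \cite{Ka} proved that a symplectic resolution is semismall and that the normalized strata of its target are themselves symplectic varieties. For the second kind, Ng\^o's Support Theorem \cite{Ng} was refined by de Cataldo, Rapagnetta and Sacc\`a \cite{dCRS}, and extended to all Lagrangian fibrations over a smooth base by de Cataldo, Kim and Schnell \cite{dCKS}. It says that the summands with a given support $Z$ form a \emph{Ng\^o string}: the cohomology of an abelian scheme over an open subset of $Z$, twisted by a local system with finite monodromy. It does not say how either object behaves at the boundary of that open subset.

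The computation of the Hodge numbers of O'Grady's tenfold in \cite{dCRS} succeeds because of an additional circumstance. The strings with proper support turn out to belong to other Lagrangian fibrations, of smaller dimension, which the authors recognize as moduli spaces of sheaves and their products. In this paper we prove that smaller fibrations of this kind always exist, with no modular interpretation at hand.

We treat resolutions and Lagrangian fibrations at once. Let $(X,\sigma)$ be a quasi-projective symplectic variety of dimension $2n$, with arbitrary symplectic singularities. An \emph{isotropic fibration} is a projective surjective morphism $f:X\to B$ with connected fibers onto a normal quasi-projective variety, such that $\sigma$ vanishes on the regular part of the general fiber. Birational morphisms are the case $\dim B=2n$, and Lagrangian fibrations are the case $\dim B=n$.

For a closed irreducible subvariety $Z\subseteq B$, the spaces $\gr^W_1H^1(f^{-1}(z),\Q)$ form a variation of Hodge structures $V_Z$ of weight one on a dense open subset $Z^o\subseteq Z$. Let $A_Z\to Z^o$ be an abelian scheme whose first cohomology is $V_Z$, and let $Z^\nu$ be the normalization of $Z$. The main result is as follows.

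\begin{thmA}
Let $f:X\to B$ be an isotropic fibration and let $Z$ be a support of $Rf_*\IC_X$. Set $k=\dim Z$, $a=\dim (A_Z/Z^o)$ and $\delta=n-(k+a)/2$.
\begin{enumerate}
\item The sum of the summands of $Rf_*\IC_X$ with support $Z$ is the Ng\^o string
\begin{equation}\label{string}
\St_Z=\bigoplus_{i=0}^{2a}\IC_Z\big(\Lambda^iV_Z\otimes L_Z\big)[-i-2\delta](-\delta),
\end{equation}
where $L_Z$ is a rational local system with finite monodromy.

\item After shrinking $Z^o$, the abelian scheme $A_Z\to Z^o$ extends to an isotropic fibration
\[
X_Z\longrightarrow Z^\nu
\]
whose total space is a $\Q$-factorial terminal symplectic variety of dimension $2n-2\delta$. If $f$ is Lagrangian, then so is this fibration.

\item At each prime divisor $D\subset Z^\nu$, the N\'eron model of $A_Z$ has unipotent rank at most one, and hence a Kodaira type (\S\ref{bdry}). Every eigenvalue of the monodromy of $L_Z$ around $D$ has order at most $N_D$, where:
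\[
\begin{array}{|c|c|c|c|c|c|}
\hline
\text{type of }D& I_j,\,II,\,III,\,IV & I_j^* & IV^* & III^* & II^*\\
\hline
N_D&1&2&3&4&6\\
\hline
\end{array}
\]

\item Statement (2) remains true over every normal finite cover $Z_1\to Z^\nu$ whose ramification indices over each $D$ are at most $N_D$.
\end{enumerate}
\end{thmA}

Call \emph{main string} of a fibration the string supported on its whole base. By (1) and (2), $\St_Z$ is the main string of $X_Z\to Z^\nu$, twisted by $L_Z$ and shifted. By (3) and (4), the twist can be removed as well if no divisor has type $IV^*$, $III^*$ or $II^*$, or if $L_Z$ has rank one. In these cases $\St_Z$ is a sum of direct summands of the main string of a symplectic variety fibered over a Galois cover of $Z^\nu$ (Corollary \ref{galois}). Theorem A also constrains the supports themselves: $Z^\nu$ has rational singularities, and it is of Calabi--Yau type when it is complete (Corollary \ref{sing}).

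Statement (2) does not follow from equality in Ng\^o's inequality. For instance, the nodal curves in a linear system on a general polarized K3 surface satisfy that equality, and the Jacobians of their normalizations form an integrable system. However, its two-form degenerates along the entire fibers over the cuspidal curves. Theorem A says that such a degeneration cannot occur on a support.

Let us indicate why. The abelian scheme $A_Z$ inherits a two-form $\sigma_A$ from the components of $f^{-1}(Z)$. Put $m=n-\delta$. If $\sigma_A^m$ vanished on all of the fiber over a divisor $D$, then $h\sigma_A^m$ would be regular for a function $h$ with a pole along $D$. We push this form into $X$ by a Gysin map, invert the operator $\sigma^m:\Omega^\delta_X\to\Omega_X^{2n-\delta}$, and project to the first term of the string. Each step preserves regularity and, because $Z$ is a support, the composition returns $h$. This is a contradiction (Proposition \ref{key}). Running the argument with $L_Z$-valued functions gives the bound on the monodromy, and the minimal model program then produces $X_Z$. When $X$ is singular, the sheaves $\Omega^p_X$ have to be replaced by their intersection-complex analogues. The facts we need about these are proved in the Appendix.

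For compact hyper-K\"ahler manifolds we prove a cohomological counterpart. Let $X$ be a projective irreducible holomorphic symplectic manifold with a Lagrangian fibration $f$. Let $T\subseteq H^2(X,\Q)$ be the transcendental part, let $\ell$ be the pull-back of an ample class on $B$, and let $\omega$ be an ample class on $X$. Denote by $\mathfrak g$ the Lie algebra generated by the Lefschetz triples of the classes in $T\oplus\Q\ell\oplus\Q\omega$. If $X$ has Picard rank two, this is the full Looijenga--Lunts--Verbitsky algebra. The Shen--Yin splitting \cite{SY} of the perverse filtration gives a decomposition $H^*(X,\Q)=\bigoplus_ZH^*(\St_Z)$.

\begin{thmB}
Each $H^*(\St_Z)$ is a $\mathfrak g$-submodule of $H^*(X,\Q)$.
\end{thmB}

As an illustration, Theorem B determines in a few lines the integer $\epsilon$ left open in \cite{dCRS} (Example \ref{eps}). Rank two Beauville--Mukai systems are the subject of \cite{FS}, and we claim no priority for this example.

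We end with the relation to other work. For Lagrangian fibrations over a smooth base, Theorem A(1) is due to \cite{Ng,dCRS,dCKS}. Our proof of it is a variant of Ng\^o's freeness argument, with local circle actions in place of a group scheme. For symplectic resolutions, Theorem A is contained in \cite{Ka}. The new content lies in (2)--(4) for fibrations of positive relative dimension. The use of minimal models to compactify Lagrangian fibrations is due to Sacc\`a \cite{Sac}. Her criterion starts from a symplectic model over the complement of a subset of codimension two, and our task is precisely to establish nondegeneracy in codimension one. The idea of playing the symplectic Lefschetz operator against the Decomposition Theorem comes from Shen--Yin \cite{SY} and Schnell \cite{Sch}. The recent work on classification \cite{FWZ,EM} analyzes the variation $V_B$ of a smooth compact $X$, and is independent of the present paper.

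Two things are not achieved here. We do not give a procedure listing the supports of a given fibration. Moreover, at a divisor of type $IV^*$, $III^*$ or $II^*$ we bound the order of each eigenvalue of the monodromy of $L_Z$, and not the order of the monodromy itself, so that we cannot always remove the twist.

\section{Notation and preliminaries}

\subsection{General notation and facts}\label{gen}

All varieties are complex and quasi-projective. For a morphism $W\to B$ and a subset $U\subseteq B$, the preimage of $U$ is $W_U$. The open subset $Z^o\subseteq Z$ is always nonsingular, and we shrink it without further notice.

We use Saito's mixed Hodge modules \cite{Sai}. As in \cite{dCRS}, the intersection complex $\IC_Z(L)$ is normalized so that it restricts to $L$, in degree zero, on $Z^o$. For an object $M$ of the derived category of mixed Hodge modules we set
\[
\Omega^p(M):=\gr^F_{-p}\mathrm{DR}(M)[p].
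\]
This is a complex with coherent cohomology. The functor $\Omega^p$ commutes with proper direct images, we have $\Omega^p(\Q_W)=\Omega^p_W$ for $W$ nonsingular, and $\Omega^p(M(-\delta)[-2\delta])=\Omega^{p-\delta}(M)[-\delta]$.

\begin{fact}\label{forms}
{\rm({\bf Regular forms})}
Let $W,W'$ be nonsingular and projective over $Z$, and let $W'\dashrightarrow W$ be a dominant rational map over $Z$. Regular forms on $W$ pull back to regular forms on $W'$. If the map is generically finite, the trace of a regular form is regular; hence a rational form whose pull-back is regular is itself regular. A rational form of top degree on $W$ is regular if and only if it is square integrable locally on $Z$.
\end{fact}

We say that a rational form on a variety over $Z$ is \emph{regular over} an open set $U$ if it is regular, over $U$, on a nonsingular birational model which is projective over $Z$. By Fact \ref{forms} the choice of model is irrelevant.

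\subsection{Symplectic varieties}\label{symp}

Following \cite{Be}, a symplectic variety is a normal irreducible variety $X$ with a closed nondegenerate algebraic two-form $\sigma$ on $X_\reg$ which extends to a resolution. We fix a projective resolution $\pi:\w X\to X$ which is an isomorphism over $X_\reg$, and we write $\sigma$ also for the extension and for its pull-backs. The variety $X$ has rational Gorenstein singularities and $\omega_X\simeq\cO_X$. Thus $R\pi_*\omega_{\w X}\simeq\cO_X\simeq R\pi_*\cO_{\w X}$. By Koll\'ar's theorem \cite{Ko}, the sheaves $R^if_*\cO_X$ are torsion free for every projective surjective $f:X\to B$.

\begin{fact}\label{leaves}
{\rm({\bf Leaves} \cite[\S2]{Ka})}
The variety $X$ has a finite stratification by nonsingular symplectic varieties, its leaves, the open one being $X_\reg$. If a nonsingular variety maps to $\w X$ and its image in $X$ lies in a leaf, then $\sigma$ and the form of the leaf have the same pull-back to it. At a point of a leaf of codimension $2c$, the variety $X$ is \'etale locally a product $S\times\mathbb A^{2n-2c}$, with $S$ symplectic of dimension $2c$ and the leaf equal to $\{s\}\times\mathbb A^{2n-2c}$.
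\end{fact}

The product decomposition in \cite{Ka} is formal. To obtain the \'etale version, take for $S$ a transversal slice and apply Artin approximation.

Set $I^p:=\Omega^p(\IC_X)$. If $X$ is nonsingular, then $I^p=\Omega^p_X$ and the next statement is elementary. The general case is proved in \S\ref{app}.

\begin{pr}\label{shl}
{\rm({\bf The complexes $I^p$})}
\begin{enumerate}
\item For $0\le p\le n$ there is an isomorphism $s:I^p\to I^{2n-p}$ which on $X_\reg$ is the wedge product with $\sigma^{n-p}$.
\item Let $W$ be a closed subset of codimension at least $w$ in a leaf of codimension $2c>0$. Then, along that leaf, $\cH^q_W(I^p)=0$ for $q\le c+w$.
\end{enumerate}
\end{pr}

\subsection{N\'eron models}

\begin{fact}\label{neron}
{\rm(\cite{Ed,HN})}
Let $A$ be an abelian scheme of relative dimension $a$ over a dense open subset of a normal variety. Let $D$ be a prime divisor with local equation $t$, and let $\mathcal N$ be the N\'eron model at the generic point of $D$. Let $\alpha,\tau,u$ be the abelian, toric and unipotent ranks of its special fiber, so that $\alpha+\tau+u=a$.
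\begin{enumerate}
\item The invariants of the monodromy around $D$ on $H^1$ have dimension $2\alpha+\tau$.
\item After a ramified base change $A$ has a semiabelian model $\mathcal N'$. The natural map from the base change of $\mathrm{Lie}\,\mathcal N$ to $\mathrm{Lie}\,\mathcal N'$ has elementary divisors $t^{c_1},\dots,t^{c_a}$, with $0\le c_j<1$ rational and exactly $u$ of the $c_j$ nonzero. The eigenvalues of the monodromy are the numbers $\exp(\pm2\pi i c_j)$.
\item Near a general point of $D$, the fiberwise $L^2$-norm of a generating invariant top form on $\mathcal N'$ is bounded below by a positive constant and above by a power of $-\log|t|$. For $\mathcal N$ the norm is multiplied by $|t|^{-(c_1+\dots+c_a)}$.
\end{enumerate}
\end{fact}

\section{The fibers of an isotropic fibration}

From now on $f:X\to B$ is an isotropic fibration. For $b\in B$ we set $V_b:=H^1(X_b,\Q)/W_0$, a pure Hodge structure of weight one. For a subvariety $Z$, the rank of $V_Z$ is denoted by $2a_Z$. In \S\ref{contr} we bound the dimension of the fibers over $Z$ in terms of $V_Z$. In \S\ref{circ} we show that $V_b$ is accounted for by circle actions near $X_b$.

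\subsection{The contraction with $\sigma$}\label{contr}

The following lemma is Matsushita's argument \cite{Ma}.

\begin{lm}\label{isot}
The form $\sigma$ vanishes on every projective manifold which maps to a fiber of $\w X\to B$.
\end{lm}

\begin{proof}
The conjugate form $\bar\sigma$ defines a holomorphic section of $R^2(f\pi)_*\cO_{\w X}=R^2f_*\cO_X$. This section vanishes generically, and the sheaf is torsion free, so it is zero. Hence $\bar\sigma$ has zero class in $H^2(\cO)$ of the given manifold, and the claim follows from Hodge theory.
\end{proof}

Let $W\to T$ be a smooth projective morphism of nonsingular varieties, and let $\sigma$ be a two-form on $W$ which vanishes on the fibers. For a tangent vector $v$ at $z\in T$, with local lifts $\tilde v$, the contraction
\[
\theta_W(v):=\sigma(\tilde v,-)|_{W_z}\in H^0(W_z,\Omega^1)
\]
is well defined. If $\theta_W(v)=\theta_W(v')=0$, then $\sigma(\tilde v,\tilde v')$ does not depend on the lifts. It is thus a regular function on $W_z$, and so it is locally constant.

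\begin{lm}\label{theta}
Let $Z\subseteq B$ be a subvariety. There are a bundle map $\theta:T_{Z^o}\to V_Z^{1,0}$ of constant rank $r_Z\le a_Z$ and a skew form $\beta$ on $\ker\theta$ with the following property. Let $T\to Z^o$ be \'etale, let $W\to T$ be smooth and projective, and let $W\to\w X$ be a morphism over $B$. Then $\theta_W(v)$ is the pull-back of $\theta(v)$, and $\sigma(\tilde v,\tilde v')=\beta(v,v')$ for $v,v'\in\ker\theta$.
\end{lm}

\begin{proof}
Let $W_0$ be the disjoint union of resolutions of the components of $\w X_{Z^o}$, and let $W_1$ be obtained in the same way from $W_0\times_{\w X}W_0$. We may assume that both are smooth over $Z^o$. As $X$ has rational singularities, $R^1\pi_*\Q=0$, so that $H^1(X_z)=H^1(\w X_z)$. By \cite[\S8]{De}, $V_z$ is the equalizer of the two pull-backs $H^1(W_{0,z})\rightrightarrows H^1(W_{1,z})$. By Lemma \ref{isot} the form $\theta_{W_0}(v)$ is defined, and both of its pull-backs equal $\theta_{W_1}(v)$. It is therefore an element $\theta(v)\in V_z^{1,0}$.

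For $v,v'\in\ker\theta$, the locally constant function $\sigma(\tilde v,\tilde v')$ on $W_{0,z}$ also has equal pull-backs to $W_{1,z}$. Since $\w X_z$ is connected, it is a constant $\beta(v,v')$. For an arbitrary $W$, the two identities can be checked over a dense open subset of $T$ after pulling back to a resolution of $W\times_{\w X}W_0$, where they are clear.
\end{proof}

\begin{lm}\label{ineq}
{\rm({\bf Dimension of the fibers})}
Let $Y\subseteq X$ be a closed irreducible subvariety whose generic point lies in a leaf of codimension $2c$. Let $Z=f(Y)$, $k=\dim Z$ and $d=\dim Y-k$. Then
\begin{equation}\label{dimineq}
2d+k\le 2n-2c+r_Z.
\end{equation}
If equality holds, then at a general point of $Y$ the form of the leaf restricts to a form of rank $k+r_Z$, and the one-forms $\theta(v)$ span a space of dimension $r_Z$.
\end{lm}

\begin{proof}
Let $W$ be a resolution of a closed subvariety of $\w X$ which is generically finite onto $Y$. At a general point, the tangent space $E$ of $W$ is a subspace of codimension $2n-2c-k-d$ in the tangent space of the leaf. By Fact \ref{leaves}, the kernel of $\sigma|_E$ has dimension at most this codimension. On the other hand, the kernel contains the vertical vectors annihilated by all the $\theta(v)$, and these form a space of dimension at least $d-r_Z$. This gives (\ref{dimineq}). In the case of equality both spaces have dimension $d-r_Z$, which gives the last assertion.
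\end{proof}

\subsection{Circle actions near a fiber}\label{circ}

\begin{lm}\label{abel}
The general fiber $F$ of $f$ is an abelian variety contained in $X_\reg$.
\end{lm}

\begin{proof}
The general fiber $F=X_b$ has canonical singularities, and $F_\reg=F\cap X_\reg$. Via $\sigma$, a covector $\xi\in T_b^*B$ defines a vector field $v_\xi$ of $X$ along $F_\reg$. At each point, $\xi\mapsto v_\xi$ is an isomorphism onto $T_F^\perp$, which contains $T_F$. The function $df(v_\xi):F_\reg\to T_bB$ is regular, hence constant. So the $\xi$ with $df(v_\xi)=0$ trivialize the tangent sheaf of $F$. By \cite[Thm 6.1]{GKKP}, $F$ is nonsingular. A projective manifold with trivial tangent bundle is an abelian variety.
\end{proof}

Let $e=\dim F$ and let $\omega$ be the class of an ample line bundle on $X$. Given any $b\in B$, let $U$ be a small connected classical neighborhood of $b$ with $H^1(X_U,\Z)=H^1(X_b,\Z)$. Let $U^o\subseteq U$ be the trace of a dense Zariski open subset of $B_\reg$ over which $f$ is smooth. It is connected, since $B$ is normal. For $x,y\in H^1(X_b,\Q)$ we set
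\[
\langle x,y\rangle:=\int_Fx\,y\,\omega^{e-1},
\]
where $F$ is any fiber over $U^o$. The pairing is zero if $e=0$. By construction, it is compatible with the maps $H^1(X_b)\to H^1(X_{b'})$ for $b'\in U$.

\begin{pr}\label{circle}
{\rm({\bf Circle actions})}
\begin{enumerate}
\item The pairing $\langle-,-\rangle$ descends to a nondegenerate pairing on $V_b$.
\item For each $x\in H^1(X_b,\Z)$ there is a holomorphic action of $\C/\Z$ on $X_U$ over $U$ such that every $y\in H^1(X_U,\Q)$ has integral $\langle x,y\rangle$ over the orbits of $\mathbb R/\Z$.
\end{enumerate}
\end{pr}

\begin{proof}
(1) Since $f_*\cO_X=\cO_B$, the exponential sequence shows that $R^1f_*\Z\to R^1f_*\cO_X$ is injective. The target is torsion free, so the restriction $H^1(X_b)\to H^1(F)$ is injective. In particular, there is nothing to prove if $e=0$.

Choose a germ of nonsingular curve mapping to $B$, with the origin going to $b$ and the other points to $U^o$. Let $F_0=\sum n_iF_i\subseteq X_b$, with $n_i>0$, be the flat limit of the fibers. The restriction to $F$ factors through $H^1(F_0)$, so that $H^1(X_b)\to H^1(F_0)$ is injective. By strictness of the weight filtration, $V_b$ embeds in $\bigoplus H^1(\w F_i)$, where the $\w F_i$ are resolutions. We have
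\[
\langle x,y\rangle=\sum n_i\int_{\w F_i}x\,y\,\omega^{e-1}.
\]
Hence the pairing factors through $V_b$, and $i\langle x,\bar x\rangle>0$ for $0\ne x\in V_b^{1,0}$.

(2) On each fiber over $U^o$, the functional $\langle x,-\rangle$ is an integral class in $H_1(F)$, that is, a period vector. These vectors form a holomorphic vertical vector field $v$ on $X_{U^o}$ whose flow at time one is the identity. The form $\sigma(v,-)$ vanishes on the fibers, so it equals $f^*\lambda$ for a one-form $\lambda$ on $U^o$. For a tangent vector $\xi$ of $U^o$, the number $\lambda(\xi)$ is, up to sign, the period of $\theta(\xi)$, namely $\langle x,\theta(\xi)\rangle$. In other words, $\pm\lambda$ is the integral along the fibers of $x\wedge\sigma\wedge\omega^{e-1}$.

Choose resolutions $X'\to X$ and $B'\to B$ such that $f$ lifts to $f':X'\to B'$. Over $U$, represent $x$ by a smooth closed one-form on $X'$ and $\omega$ by a smooth closed $(1,1)$-form. The current $f'_*(x\wedge\sigma\wedge\omega^{e-1})$ is closed. It has type $(1,0)$, because the $(1,0)$-part of $x$ would contribute in type $(2,-1)$. It is therefore a holomorphic one-form on $B'_U$, and it extends $\pm\lambda$. Consequently $f^*\lambda$ is holomorphic on $X'_U$, hence on the regular locus of $X_U$. Thus $v$ extends to this regular locus and, by normality, to $X_U$. The extension is vertical and $f$ is proper, so its flow exists for all complex times. By continuity the flow has period one.
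\end{proof}

\section{The Ng\^o strings of an isotropic fibration}

This section contains the proof of Theorem A(1), followed by a description of $L_Z$ in terms of irreducible components. We fix a support $Z$ of $\cK:=Rf_*\IC_X$ and write $k=\dim Z$, $a=a_Z$, $r=r_Z$.

\subsection{The shape of the string}

\begin{lm}\label{top}
Let $z\in Z$ be general and put $j_0=2n-k+r$. Then $H^j(X_z,\IC_X)=0$ for $j>j_0$, and the map $H^{j_0}_c(X_z\cap X_\reg,\Q)\to H^{j_0}(X_z,\IC_X)$ is surjective.
\end{lm}

\begin{proof}
Along a leaf of codimension $2c>0$, the stalks of $\IC_X$ vanish in degrees $\ge2c$. By (\ref{dimineq}), the leaf meets $X_z$ in a set of real dimension at most $j_0-2c$. So the singular leaves contribute only in degrees $<j_0$. Finally, $X_z\cap X_\reg$ has real dimension at most $j_0$.
\end{proof}

\begin{pr}\label{shape}
We have $r=a$, the number $\delta=n-(k+a)/2$ is an integer, and the summands of $\cK$ with support $Z$ are given by (\ref{string}) for a variation $L_Z$ of weight zero.
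\end{pr}

\begin{proof}
Write the summands with support $Z$ as $\bigoplus_j\IC_Z(K^j)[-j]$. If $i:Z^o\to B$ is the inclusion, the support conditions for intersection complexes identify $K^j$ with the image of $\cH^j(i^!\cK)\to\cH^j(i^*\cK)$. So $K_z:=\bigoplus K^j_z$ is a canonical Hodge substructure of $H^*(X_z,\IC_X)$, and it is preserved by every morphism $\cK\to\cK[l]$ defined near $z$. Verdier duality exchanges $K^j$ and $K^{4n-2k-j}$. By Lemma \ref{top},
\begin{equation}\label{ampl}
K^j\neq0\quad\Longrightarrow\quad 2n-k-r\le j\le 2n-k+r.
\end{equation}

Let $z\in Z$ be general and let $U$ be as in \S\ref{circ}. Each $y\in H^1(X_z,\Q)$ acts on $\cK|_U$ by cup product. Let $x$ be an integral class. The pull-backs of $\IC_X$ to $\C/\Z\times X_U$ by the action of Proposition \ref{circle} and by the projection are both the intersection complex. Pulling back by the action and integrating over the circle, we obtain a morphism $\iota_x:\cK|_U\to\cK|_U[-1]$. The action pulls $y$ back to $y+\langle x,y\rangle\,dt$, whence
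\begin{equation}\label{cliff}
\iota_x\circ y+y\circ\iota_x=\langle x,y\rangle\,\mathrm{id}.
\end{equation}
Choose $y_1,\dots,y_{2a}$ lifting a basis of $V_z$. By Proposition \ref{circle}(1), there are rational combinations $\iota_1,\dots,\iota_{2a}$ of the $\iota_x$ such that $\iota_iy_j+y_j\iota_i$ is the identity for $i=j$ and is zero otherwise.

Let $L\subseteq K_z$ be the nonzero graded piece of lowest degree. It is killed by the $\iota_i$. Applying products of the $\iota_i$, we see that the multiplication $\Lambda(y_1,\dots,y_{2a})\otimes L\to K_z$ is injective. The degrees occurring in $K_z$ therefore span an interval of length at least $2a$. As $r\le a$, (\ref{ampl}) forces $r=a$ and $L=K_z^{2n-k-a}$. The image of the multiplication is stable under the $y_j$ and the $\iota_i$. If the quotient were nonzero, the same argument would show that it is nonzero in degree $2n-k-a$, which is false. So the multiplication is bijective.

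If $y\in W_0H^1(X_z)$, then by (\ref{cliff}) the space $yL$ is killed by all the $\iota_i$. It lies in $\bigoplus y_jL$, so it is zero. Thus $W_0$ acts trivially on $K_z$, and cup product induces isomorphisms
\[
\Lambda^iV_Z\otimes K^{2n-k-a}\xrightarrow{\ \sim\ }K^{2n-k-a+i}
\]
of variations of Hodge structures. In particular $K^{j_0}\ne0$. By Lemma \ref{top}, $X_z\cap X_\reg$ then has real dimension exactly $j_0=2n-k+a$. Hence $k+a$ is even, and we set $L_Z:=K^{2\delta}(\delta)$.
\end{proof}

\subsection{The local system $L_Z$ and the irreducible components}\label{comp}

Set $d:=\delta+a$, so that $2d+k=2n+a$. Let $Y$ be the union of the irreducible components of $X_Z$ which dominate $Z$ with relative dimension $d$. These components realize equality in (\ref{dimineq}) with $c=0$. In particular they meet $X_\reg$, and they have codimension $\delta$ in $X$.

Let $\w Y\to\w X$ be a resolution of the strict transform of $Y$, with induced maps $j:\w Y\to X$ and $g:\w Y\to Z$. Let $\cP:=g_*\Q|_{Z^o}$. This is the permutation local system on the $d$-dimensional components of the fibers. Choose a projection $R\pi_*\Q\to\IC_X$ which is the identity on $X_\reg$, and a projection of $\cK$ onto the first term of (\ref{string}). Composing the former with the Gysin morphism of $\w Y\to\w X$, we have morphisms
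\begin{equation}\label{gys}
\gamma:Rj_*\Q_{\w Y}(-\delta)[-2\delta]\to\IC_X,\qquad q:\cK\to\IC_Z(L_Z)(-\delta)[-2\delta].
\end{equation}
The composition $q\circ Rf_*\gamma$ induces a morphism of variations $\rho:\cP\to L_Z$.

\begin{lm}\label{surj}
The morphism $\rho$ is surjective. In particular, $L_Z$ has finite monodromy and Hodge type $(0,0)$.
\end{lm}

\begin{proof}
By Verdier duality, the transpose of $\rho$ at a general point $z$ is a composition
\[
L_{Z,z}^\vee\longrightarrow H^{2d}(X_z,\IC_X)\longrightarrow H^{2d}(\w Y_z,\Q).
\]
The first map is the inclusion of a direct summand. By Lemma \ref{top}, $H^{2d}_c(X_z\cap X_\reg)$ surjects onto the middle term. Its map to the last term is bijective, as both spaces have a basis indexed by the $d$-dimensional components of $X_z$. So the second map is bijective.
\end{proof}

\section{The two-form on the abelian scheme $A_Z$}

We keep the notation of the previous section and write $A=A_Z$ and $m=n-\delta=(k+a)/2$. We first construct a two-form $\sigma_A$ on $A$ (\S\ref{constr}). We then prove Proposition \ref{key}, which is the central step of the paper, and translate it into a statement about N\'eron models (\S\ref{bdry}).

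\subsection{Construction of the form}\label{constr}

\begin{setup}\label{cover}
Let $\nu:Z'\to Z$ be the normalization of $Z$ in a finite Galois extension of its function field, with group $\Gamma$. We choose it so that, over $Z^o$, each component of $\w Y\times_ZZ'$ has connected fibers and a section. Let $W_1,\dots,W_l$ be nonsingular models of these components, projective over $Z'$ and mapping to $\w Y$. The local systems $\cP$ and $L_Z$ become constant on $Z'$, and we view them as representations of $\Gamma$.
\end{setup}

Restriction maps $V_Z$ to the first cohomology of the fibers of $W_i$. Rescale the identification of $V_Z$ with the first cohomology of $A$ so that all these maps are integral. Using the sections and the relative Albanese maps, we see that they are induced by rational maps $p_i:W_i\dashrightarrow A$ over $Z$, which are morphisms over $Z^o$. Since $r=a$, the forms $\theta(v)$ are all the invariant one-forms on the fibers of $A$. The equality case of Lemma \ref{ineq} shows that $p_i$ is dominant and that $\sigma^m\ne0$ on $W_i$.

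\begin{lm}\label{sigmaA}
There is a closed two-form $\sigma_A$ on $A$ which vanishes on the fibers, is regular over $Z$, and satisfies $p_i^*\sigma_A^m=\sigma^m$ on every $W_i$. After shrinking $Z^o$, it is symplectic.
\end{lm}

\begin{proof}
Let $W'\subseteq W_1$ be the intersection of $\delta$ general very ample divisors. The map $W'\dashrightarrow A$ is dominant and generically finite. Let $\sigma_A$ be the trace of $\sigma|_{W'}$ divided by the degree. It is closed, and it is regular over $Z$ by Fact \ref{forms}. By Lemma \ref{theta}, each local branch of $\sigma|_{W'}$ vanishes on the fibers of $A$, has contraction $\theta$, and induces $\beta$ on $\ker\theta$. The same is then true of their average $\sigma_A$.

At a general point of $W_i$, the forms $\sigma$ and $p_i^*\sigma_A$ thus vanish on the fiber and have the same $\theta$ and $\beta$. Their difference comes from a skew form on the tangent space of $Z$ which vanishes on $\ker\theta$. Let $\phi_1,\dots,\phi_a$ be a basis of the annihilator of $\ker\theta$. At this point we can write
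\[
\sigma=\sum_{j=1}^a\phi_j\wedge\zeta_j+\beta',\qquad p_i^*\sigma_A=\sum_{j=1}^a\phi_j\wedge(\zeta_j+\psi_j)+\beta',
\]
where $\psi_j$ and $\beta'$ come from $Z$. In the expansion of either $m$-th power, a term with fewer than $a$ factors $\zeta_j$ contains more than $2m-a=k$ covectors of $Z$, so it vanishes. The remaining term is the same for both forms. Hence $p_i^*\sigma_A^m=\sigma^m\ne0$. The canonical bundle of $A$ is trivial on the fibers, so the zero locus of $\sigma_A^m$ does not dominate $Z$.
\end{proof}

\subsection{Inverting the symplectic form}

We regard an element $h\in(\C(Z')\otimes L_Z)^\Gamma$ as a vector of rational functions on $Z'$. Then $h\sigma_A^m$ is a vector of rational forms of top degree on $A\times_ZZ'$.

\begin{pr}\label{key}
{\rm({\bf The form $\sigma_A^m$ absorbs no poles})}
Let $U\subseteq B$ be a Zariski open subset meeting $Z$, and let $h\in(\C(Z')\otimes L_Z)^\Gamma$. If $h\sigma_A^m$ is regular over $U$, then $h$ is regular on $\nu^{-1}(U)$.
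\end{pr}

\begin{proof}
By Lemma \ref{surj}, $\rho$ has a $\Gamma$-equivariant section. Let $\tilde h\in(\C(Z')\otimes\cP)^\Gamma$ be the image of $h$ under it. Such an element is the same thing as a rational function on $\w Y$ which is constant on the components of the general fiber of $g$; its coordinates are its pull-backs to the $W_i$. These coordinates are linear combinations of those of $h$. By the hypothesis and Lemma \ref{sigmaA}, $\tilde h\sigma^m$ is regular over $U$ on each $W_i$. By Fact \ref{forms},
\[
\tilde h\sigma^m\in H^0(\w Y_U,\Omega^{2m}).
\]

Apply the functors $\Omega^\bullet$ of \S\ref{gen} to (\ref{gys}). The source of $\gamma$ is supported on $Y$, so we obtain maps
\[
\gamma:H^0(\w Y_U,\Omega^p)\longrightarrow H^\delta_Y(X_U,I^{p+\delta}).
\]
If $Z''\to Z'$ is a resolution, then $\IC_Z(L_Z)$ is a direct summand of the direct image of $\Q_{Z''}\otimes L_Z$. As $Z'$ is normal, $q$ gives a map
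\[
q:H^\delta_Y(X_U,I^\delta)\longrightarrow\cO_{Z'}(\nu^{-1}U)\otimes L_Z.
\]
These maps commute with shrinking $U$. Note that $2m+\delta=2n-\delta$. Let $s:I^\delta\to I^{2n-\delta}$ be the isomorphism of Proposition \ref{shl}, and set
\[
\xi:=s^{-1}\gamma(\tilde h\sigma^m)\in H^\delta_Y(X_U,I^\delta).
\]
The vector $q(\xi)$ is regular on $\nu^{-1}(U)$, so it is enough to prove that $q(\xi)=h$.

To do so we may replace $U$ by any smaller open set which meets $Z$. We may thus assume that $U\cap Z\subseteq Z^o$, that $\tilde h$ is regular, and that each component of the intersection of $Y_U$ with a leaf dominates $Z$. Now $\gamma(\tilde h)$ is defined. On $g_*\cO_{\w Y}=\cO_{Z^o}\otimes\cP$ the composition $q\gamma$ is $1\otimes\rho$, so that $q\gamma(\tilde h)=h$. It remains to show that
\begin{equation}\label{comm}
s\,\gamma(\tilde h)=\gamma(\tilde h\sigma^m)\quad\text{in }H^\delta_Y(X_U,I^{2n-\delta}).
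\end{equation}

Let $W\subset Y_U$ be a nowhere dense closed subset outside which $X$ is nonsingular along $Y$ and $j$ is a closed embedding. Away from $W$, the map $\gamma$ is the ordinary Gysin map and $s$ is the product with $\sigma^m$, so (\ref{comm}) holds there by the projection formula. The difference of the two sides therefore comes from $H^\delta_W(X_U,I^{2n-\delta})$.

We claim that $H^i_W(X_U,I^p)=0$ for all $p$ and all $i\le\delta$. It suffices to check the vanishing of the local cohomology sheaves along each leaf. On $X_\reg$, the sheaf $I^p$ is locally free and $W$ has codimension greater than $\delta$. Consider a leaf of codimension $2c>0$. By (\ref{dimineq}) it meets $Y_U$ in dimension at most $k+d-c$, hence in codimension at least
\[
(2n-2c)-(k+d-c)=\delta-c
\]
inside the leaf. Proposition \ref{shl}(2) gives the vanishing in degrees $\le c+(\delta-c)=\delta$. This proves the claim, and with it (\ref{comm}).
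\end{proof}

\subsection{The behavior along the divisors of $Z^\nu$}\label{bdry}

Let $D\subset Z^\nu$ be a prime divisor with local equation $t$, and let $D_0\subset Z$ be its image.

\begin{lm}\label{kod}
The invariants of the monodromy of $V_Z$ around $D$ have dimension at least $2a-2$. The N\'eron model of $A$ at $D$ has unipotent rank at most one, and the same holds at every divisor of a normal finite cover of $Z^\nu$.
\end{lm}

\begin{proof}
All the fibers of $Y\to Z$ have dimension at least $d$. Applying (\ref{dimineq}) over $D_0$, we get $2d+k-1\le2n+a_{D_0}$, that is, $a_{D_0}\ge a-1$. Let $b\in D_0$ be general and let $z\in Z^o$ be close to $b$. The image of $H^1(X_b)\to V_z$ consists of invariants. This map preserves $\langle-,-\rangle$, which has rank $2a_{D_0}$ on the source by Proposition \ref{circle}. So the image has dimension at least $2a-2$. The invariants can only grow on a cover. In the notation of Fact \ref{neron} we obtain $2u+\tau\le2$.
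\end{proof}

By Lemma \ref{kod}, at most one of the numbers $c_j$ of Fact \ref{neron} is nonzero. Let $c_D\in[0,1)$ be their sum. If $c_D\ne0$, then $\exp(\pm2\pi ic_D)$ are the only eigenvalues different from $1$ of a rational matrix, so they have order $2$, $3$, $4$ or $6$. The \emph{Kodaira type} of $D$ is, by definition, that of an elliptic curve with the same value of $c_D$:
\[
\begin{array}{|c|c|c|c|c|c|c|c|c|}
\hline
c_D&0&1/6&1/4&1/3&1/2&2/3&3/4&5/6\\
\hline
\text{type}&I_j&II&III&IV&I_j^*&IV^*&III^*&II^*\\
\hline
\end{array}
\]
The index $j\ge0$ plays no role. The integer $N_D$ in Theorem A is $\lfloor1/(1-c_D)\rfloor$.

Write $\sigma_A^m$ as the product of a rational function on $Z$, a generating invariant top form on the N\'eron model, and a local volume form of $Z^\nu$. Let $o_D$ be the order of this function along $D$. It is the order of vanishing of $\sigma_A^m$ along the identity component of the special fiber of the N\'eron model. Since $\sigma_A$ is regular over $Z$, we have $o_D\ge0$. Put
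\[
\lambda_D:=o_D+1-c_D.
\]
By Fact \ref{neron}(3), for a real number $\kappa$ and near a general point of $D$,
\begin{equation}\label{l2}
|t|^{-\kappa}\sigma_A^m\ \text{ is square integrable}\quad\Longleftrightarrow\quad\kappa<\lambda_D.
\end{equation}
The same definitions apply to a divisor $D_1$ of a normal finite cover. If $D_1$ lies over $D$ with ramification index $N$, then (\ref{l2}) gives
\begin{equation}\label{ram}
\lambda_{D_1}=N\lambda_D.
\end{equation}

\begin{pr}\label{thresh}
We have $o_D=0$, and every eigenvalue of the monodromy of $L_Z$ around $D$ has order at most $N_D$. If $D_1$ lies over $D$ with ramification index at most $N_D$, then $o_{D_1}=0$.
\end{pr}

\begin{proof}
Let $\mu\ge1$ be the order of an eigenvalue; there is one, because $L_Z\ne0$. We show that $\lambda_D\le1/\mu$.

Let $D'\subset Z'$ be a divisor over $D$, with ramification index $N$. Its inertia group is cyclic of order $N$, and $\mu$ divides $N$. Since $L_Z$ is rational, every character of order $\mu$ of the inertia group occurs in $L_Z\otimes\C$. Choose $\psi\in\C(Z')$ with a pole of order $N/\mu$ along $D'$ and no pole along the other divisors over $D_0$. Choose an eigenvector $v$ such that the leading term of $\psi\otimes v$ along $D'$ is invariant under inertia. The decomposition group modulo inertia acts faithfully on $\C(D')$. So, by independence of field automorphisms, the leading coefficient of $\psi$ can be chosen so that
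\[
h:=\sum_{\tau\in\Gamma}\tau(\psi\otimes v)
\]
still has a pole of order $N/\mu$ along $D'$. Thus $h$ grows like $|t|^{-1/\mu}$ along the divisors over $D$, and it is regular along the other divisors over $D_0$.

Suppose that $1/\mu<\lambda_D$. By (\ref{l2}) and Fact \ref{forms}, $h\sigma_A^m$ is then regular over a Zariski neighborhood of the generic point of $D_0$. This contradicts Proposition \ref{key}.

We have shown that $o_D+1-c_D\le1/\mu\le1$. As $c_D<1$, the nonnegative integer $o_D$ is zero, and then $\mu\le1/(1-c_D)$. If $D_1$ has ramification index at most $N_D$, then (\ref{ram}) gives $\lambda_{D_1}\le N_D(1-c_D)\le1$. Since $c_{D_1}<1$, we conclude in the same way that $o_{D_1}=0$.
\end{proof}

\section{Proofs of Theorems A and B}

\subsection{Proof of Theorem A}

We use the following case of \cite[Thm 1.8]{Bi}.

\begin{fact}\label{mmp}
Let $W\to T$ be a projective surjective morphism with connected fibers, with $W$ nonsingular and $T$ normal. Suppose that $K_W\sim E$, where $E$ is effective and does not dominate $T$. Suppose also that each prime divisor of $T$ is the image of a prime divisor of $W$ which is not a component of $E$. Then a minimal model program of $W$ over $T$, with scaling of an ample divisor, terminates with a model on which the transform of $E$ is zero.
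\end{fact}

\begin{proof}[Proof of Theorem A]
Part (1) is Proposition \ref{shape} together with Lemma \ref{surj}. Part (3) is Lemma \ref{kod} together with Proposition \ref{thresh}. We prove (2) and (4) at the same time, (2) being the case $Z_1=Z^\nu$.

Let $W\to Z_1$ be a nonsingular projective model of the base change of $A$ which agrees with it over $Z^o$. There are finitely many prime divisors $D_1\subset Z_1$ which do not lie over $Z^o$. After blowing up, we may assume that for each of them the identity component of the special fiber of the N\'eron model appears as a divisor on $W$. By Lemma \ref{sigmaA}, $\sigma_A$ is regular on $W$, and $E:=\mathrm{div}(\sigma_A^m)$ is an effective canonical divisor which is empty over $Z^o$. By Proposition \ref{thresh}, none of these identity components is contained in $E$. So Fact \ref{mmp} applies.

Let $X_{Z_1}\to Z_1$ be the resulting model. It is $\Q$-factorial and terminal. It agrees with $W$ over $Z^o$, because at each step the curves on which the canonical class is negative lie in the transform of $E$. The form $\sigma_A$ is regular on any resolution of $X_{Z_1}$ by Fact \ref{forms}. Its top power vanishes along no divisor of $X_{Z_1}$, so it is nondegenerate on the regular locus. Hence $X_{Z_1}$ is a symplectic variety of dimension $2m=2n-2\delta$, and its general fiber over $Z_1$ is isotropic.

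If $f$ is Lagrangian, all its fibers have dimension at least $n$. Then (\ref{dimineq}) gives $r\ge k$, while $r\le k$ by definition. So $a=r=k$, and the new fibration is Lagrangian.
\end{proof}

\begin{cor}\label{galois}
{\rm({\bf Removing the twist})}
Let $L\subseteq L_Z$ be a rational sub-local system with monodromy group $G$, and let $\nu_1:Z_1\to Z$ be the normalization of $Z$ in the associated $G$-cover. Assume either that no divisor of $Z^\nu$ has type $IV^*$, $III^*$ or $II^*$, or that $L$ is irreducible and $G$ is abelian. Then $A_Z$ extends to an isotropic fibration of a symplectic variety over $Z_1$. If $\St$ is its main string, then
\[
\bigoplus_i\IC_Z(\Lambda^iV_Z\otimes L)[-i]\simeq\big(\nu_{1*}\St\otimes L\big)^G.
\]
\end{cor}

\begin{proof}
The ramification index over $D$ is the order of the local monodromy of $L$. In the first case $N_D\le2$, and in the second case all the eigenvalues of an element of $G$ have the same order. In both cases Theorem A(3) shows that the index is at most $N_D$, so Theorem A(4) applies. The main string is $\St=\bigoplus\IC_{Z_1}(\Lambda^i\nu_1^*V_Z)[-i]$, and the formula follows because $\nu_1$ is finite.
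\end{proof}

\begin{cor}\label{sing}
The normalization of a support has rational singularities. If it is complete, it carries an effective $\Q$-divisor $\Delta$ such that $(Z^\nu,\Delta)$ is klt and $K_{Z^\nu}+\Delta\sim_\Q0$.
\end{cor}

\begin{proof}
The variety $X_Z$ is terminal with trivial canonical class. Apply \cite{Fu} and \cite[Thm 0.2]{Am} to $X_Z\to Z^\nu$.
\end{proof}

\begin{ex}
{\rm({\bf The bounds $N_D$ are attained})
Let $N\in\{2,3,4,6\}$, and let $E$ be an elliptic curve with a group automorphism of order $N$. The group $\Z/N$ acts symplectically on $T^*E=E\times\mathbb A^1$. Let $S\to C$ be a symplectic elliptic surface over an affine curve, with a single singular fiber, of type $I_N$, over a point $0$. Choose it with an $N$-torsion section whose translation permutes the components of that fiber cyclically. Then
\[
X=(T^*E\times S)/(\Z/N)\longrightarrow \mathbb A^1/(\Z/N)\times C
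\]
is a Lagrangian fibration of a nonsingular fourfold. The line $Z$ over $0\in C$ is a support. At its origin we have $c_D=1-1/N$, and the monodromy of $L_Z$ has as eigenvalues all the nontrivial $N$-th roots of unity.}
\end{ex}

\subsection{Proof of Theorem B}

Let $\eta=\omega-c\ell$, where $c\in\Q$ is chosen so that $\eta$ is isotropic for the Beauville--Bogomolov form. Set $P^i:={}^p\cH^{i+n}(Rf_*\Q_X)$. By \cite[\S3 and Appendix A]{SY}, the perverse filtration has a multiplicative splitting
\begin{equation}\label{sy}
H^*(X,\Q)\simeq\bigoplus_iH^{*-i-n}(B,P^i),
\end{equation}
for which $\ell$, the classes in $T$, and $\eta$ have perverse degree $i=0$, $1$ and $2$, respectively. The decomposition of the $P^i$ by strict support splits the right-hand side canonically into the spaces $H^*(\St_Z)$.

\begin{proof}[Proof of Theorem B]
Under (\ref{sy}), each of the classes above acts by the map it induces on the graded pieces of the perverse filtration. The class $\ell$ comes from $B$, so it acts on the cohomology of each summand of $P^i$. The class $\eta$ acts through morphisms of perverse sheaves $P^i\to P^{i+2}$, and these respect strict supports.

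Let $x\in T$. The Hodge structure $T$ is pure and irreducible, and $\sigma$ vanishes on a resolution of each fiber by Lemma \ref{isot}. So $T$ maps to zero in the cohomology of that resolution. Its image in $H^2(X_b)$ then lies in $W_1$, and is zero by strictness. Consequently the morphism $x:Rf_*\Q\to Rf_*\Q[2]$ vanishes locally on $B$ in the classical topology, and so do its components with respect to a fixed decomposition of $Rf_*\Q$.

The action of $x$ on (\ref{sy}) is induced by the components in $\mathrm{Ext}^1(P^i,P^{i+1})$. Let $Q\subseteq P^i$ and $Q'\subseteq P^{i+1}$ be summands with different strict supports. The complex $R\mathcal Hom(Q,Q')$ has no cohomology in negative degrees, since $Q$ and $Q'$ are perverse. It has none in degree zero either, since there is no nonzero morphism $Q\to Q'$ over any open set. Hence $\mathrm{Ext}^1(Q,Q')$ injects into the global sections of the first cohomology sheaf, and a locally trivial class is zero. So $x$ preserves each $H^*(\St_Z)$.

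The projector onto $H^*(\St_Z)$ thus commutes with the grading and with multiplication by every class in $T\oplus\Q\ell\oplus\Q\omega$. An endomorphism which commutes with the raising operator and the grading of an $\mathfrak{sl}_2$-triple commutes with the lowering operator as well. So the projector commutes with $\mathfrak g$.
\end{proof}

\begin{ex}\label{eps}
{\rm Let $(S,H)$ be a polarized K3 surface of genus two and Picard rank one, and consider the tenfold $M_{(0,2,1)}(S)\to|2H|$, which is of K3$^{[5]}$-type and has Picard rank two. In \cite{dCRS} the string supported on the locus of double curves is shown to occur with multiplicity $\epsilon\in\{0,1\}$ for this fibration, and with multiplicity $1+\epsilon$ for O'Grady's tenfold. Its cohomology is that of a fourfold of K3$^{[2]}$-type, so it has dimension $324$.

By \cite[\S3]{GKLR}, the cohomology of a manifold of K3$^{[5]}$-type is a sum of six irreducible $\mathfrak g$-modules, of dimensions $25$, $300$, $2900$, $5175$, $52026$ and $115830$. It has no submodule of dimension $324$. By Theorem B, $\epsilon=0$.}
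\end{ex}

\section{Appendix: The symplectic form on the intersection complex}\label{app}

Here we prove Proposition \ref{shl}. Symplectic hard Lefschetz for the intersection cohomology of varieties with isolated singularities is due to Tighe \cite{Ti}. We need a local statement without restriction on the singularities, so we give a complete argument. It rests on the following standard properties of $I^p=\Omega^p(\IC_X)$, where $\dim X=2n>0$, $x$ is a closed point, and $0\le p\le2n$; see \cite{Sai}.

\begin{enumerate}
\item[(a)] We have $\cH^q(I^p)=0$ for $p+q>2n$.
\item[(b)] We have $R\mathcal Hom(I^p,\omega_X)\simeq I^{2n-p}$. By local duality, $H^q_x(I^p)=0$ if and only if $\cH^{2n-q}(I^{2n-p})_x=0$. In particular, $H^q_x(I^p)=0$ for $p+q<2n$.
\item[(c)] There is a spectral sequence of analytic stalks $E_1^{p,q}=\cH^q(I^p)_x\Rightarrow\cH^{p+q}(\IC_X)_x\otimes\C$. Its abutment vanishes in degree $2n$.
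\end{enumerate}

By the Decomposition Theorem, $I^p$ is a direct summand of $R\pi_*\Omega^p_{\w X}$. For $p\le n$, define $s:I^p\to I^{2n-p}$ as the inclusion, followed by the product with $\sigma^{n-p}$, followed by the projection. It is an isomorphism on $X_\reg$, and it is the identity if $p=n$.

\begin{proof}[Proof of Proposition \ref{shl}]
We show by induction on $n\ge1$ that $s$ is an isomorphism and that, for every closed point $x$ and every $p$,
\begin{equation}\label{van}
\cH^q(I^p)_x=0\ \text{ for }q\ge n,\qquad H^q_x(I^p)=0\ \text{ for }q\le n.
\end{equation}

{\bf Step 1: the leaves of positive dimension.}
Let $\Sigma$ be a leaf of codimension $2c$, with $0<c<n$. In the product decomposition of Fact \ref{leaves}, each $I^p$ is a direct sum of pull-backs of the corresponding complexes on $S$. By (\ref{van}) for $S$, its cohomology at the points of $\Sigma$ vanishes in degrees $\ge c$, and its local cohomology along $\Sigma$ vanishes in degrees $\le c$. So, at these points, $I^p\simeq\tau_{\le c-1}Ru_*u^*I^p$, where $u$ is the inclusion of the complement of $\Sigma$ in a neighborhood. If $s$ is an isomorphism on that complement, it is therefore an isomorphism along $\Sigma$. Proceeding by increasing codimension, we find that $s$ is an isomorphism outside a finite set.

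{\bf Step 2: vanishing at a point.}
Let $x$ be any closed point and let $X^*$ be the punctured spectrum of its local ring. Fix $p<n$ and put $p'=2n-p\ge p+2$. By Step 1, the right vertical arrow in the commutative square
\begin{equation}\label{square}
\begin{array}{ccc}
\cH^q(I^p)_x&\longrightarrow&H^q(X^*,I^p)\\
\downarrow&&\downarrow\\
\cH^q(I^{p'})_x&\longrightarrow&H^q(X^*,I^{p'})
\end{array}
\end{equation}
is bijective. By (b), the top arrow is injective for $q<p'$. By (a), the bottom left term is zero for $q>p$. Hence $\cH^q(I^p)_x=0$ for $p<q<p'$.

In particular, $E_1^{p,2n-1-p}=0$ for all $p<n$. For $p\le n$, the term $E_1^{p,2n-p}$ therefore receives no nonzero differential on any page. By (a), it supports none either. So it survives to the abutment, and it is zero by (c). We have proved that $\cH^q(I^p)_x=0$ for $q>p$ when $p<n$, and that $\cH^n(I^n)_x=0$. Together with (a), this gives the first half of (\ref{van}). The second half follows by (b).

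{\bf Step 3: the isomorphism.}
Let $p<n$. For $q>p$, both terms on the left of (\ref{square}) vanish. By Step 2 and (b), both $H^q_x(I^p)$ and $H^q_x(I^{p'})$ vanish for $q<p'$. So both horizontal arrows in (\ref{square}) are bijective for $q\le p'-2$, and in particular for $q\le p$. Thus $s$ is an isomorphism at $x$. This completes the induction and proves (1).

For (2), use the product decomposition once more. By (\ref{van}) for $S$, the local cohomology of $I^p$ along the leaf is concentrated in degrees $\ge c+1$, and its cohomology sheaves are free over the structure sheaf of the factor $\mathbb A^{2n-2c}$. Taking supports in a subset of codimension at least $w$ of the leaf raises the lowest degree to at least $c+1+w$.
\end{proof}

\end{document}
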